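\documentclass{siamltex}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}
\newtheorem{remark}{Remark}[section]
\newtheorem{condition}{Condition}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\Var{\mathrm{Var}}
\def\tr{\mathrm{tr}\,}
\def\one{\mathbf{1}}
\def\Nn{\mathcal{N}}
\def\Ii{\mathcal{I}}
\def\Ee{\mathcal{E}}
\def\score{\mathfrak{s}}
\def\ip#1#2{\langle #1,#2\rangle}

\title{Landau--Peierls fluctuations and Helfrich's law for a stack of impenetrable membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Landau--Peierls instability is the prediction that thermal fluctuations destroy the periodic order of a three-dimensional stack of fluid layers. It is usually derived from harmonic elasticity, which presupposes a compression modulus. In Helfrich's model of a lamellar phase the layers interact only through the constraint that they do not cross, so the modulus has to be generated by entropy. We prove that the covariance of this model is bounded above and below, at every wave vector, by universal multiples of the covariance of a harmonic smectic with modulus $D^{-4}$, where $D\ge1$ is the mean spacing. The bounds are uniform in the volume and in $D$. It follows that the variance of the layer displacement is of exact order $D^2$ times the logarithm of the distance, and that there are no Bragg peaks. We also prove Helfrich's law that the pressure is of order $D^{-3}$, with a crossover to $D^{-1}$ at the microscopic cutoff.
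\end{abstract}

\section{Introduction}\label{intro}

In this paper we determine, up to universal factors, the covariance and the pressure of a stack of fluid membranes that cannot cross. Such stacks model the lamellar phases of lipids and surfactants. They are a standard example for the argument of Peierls and Landau, \cite{Peierls,Landau}, that a three-dimensional system cannot be periodic in one direction only. Caill\'e, \cite{Caille}, worked out the consequences for scattering, and these have been observed in membrane stacks, \cite{Safinya}.

The model we study is due to Helfrich, \cite{Helfrich}. The $n$-th membrane is the graph of $h_n(x)=nD+u_n(x)$ over a two-dimensional lattice, and a configuration has weight
\begin{equation}\label{model:intro}
\exp\Big(-\frac12\sum_{n,x}(\Delta h_n(x))^2\Big)\prod_{n,x}\one\{h_{n-1}(x)<h_n(x)\}\,.
\end{equation}
The energy contains no term that resists compression. Helfrich replaced the constraint by a quadratic coupling between neighboring layers and fixed its strength self-consistently. He obtained a modulus of order $D^{-4}$ and a pressure of order $D^{-3}$. Monte Carlo simulations support this scaling, \cite{JK,GK}. It was questioned in \cite{Freund}, where a pressure of order $D^{-1}$ was proposed, and later numerical work attributed that behavior to very small spacings, \cite{AG,HLS}.

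We are not aware of a proof of these predictions for \eqref{model:intro}. The closest rigorous results concern surfaces with gradient energy between walls or in layers, \cite{BEF}, and a single membrane that is free or constrained by a fixed wall, \cite{CDH,BDKS}. A hard constraint obstructs both of the usual tools. Upper bounds on fluctuations come from the Brascamp--Lieb inequality, \cite{BL}, which gains nothing from a potential whose Hessian vanishes wherever it is finite; see \cite{MP} for this difficulty in gradient models. Lower bounds come from deformations of Mermin--Wagner type, \cite{Mermin}, which must be modified to respect the constraint, \cite{Richthammer,MilosPeled}. Here the modification must also be sharp in $D$, although the layers touch only rarely when $D$ is large.

Our main result is that the harmonic theory gives the correct order at every wavelength. Let $S(k,q)$ be the structure factor of $u$, where $k$ is parallel and $q$ is normal to the layers. For all $D\ge1$ we prove
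\begin{equation}\label{main:intro}
\frac{c}{|k|^4+D^{-4}q^2}\le S(k,q)\le\frac{C}{|k|^4+D^{-4}q^2}\,,
\end{equation}
with universal constants $c,C>0$ (Theorems~\ref{upper} and \ref{lower}). Summing over wave vectors gives the Landau--Peierls law
\begin{equation}\label{LP:intro}
\Var\big(h_n(x)-h_0(0)\big)\asymp D^2\log\Big(1+|n|+\frac{|x|^2}{D^2}\Big)
\end{equation}
whenever $n\neq0$ or $|x|\ge D$, and the absence of Bragg peaks (Theorem~\ref{LP}). For all $D>0$ we also show that the pressure satisfies
\begin{equation}\label{pressure:intro}
p(D)\asymp\min(D^{-1},D^{-3})
\end{equation}
(Theorem~\ref{helfrich}). Thus Helfrich's law holds as soon as the distance between collisions, which is $D$ in these units, exceeds the lattice spacing.

For the upper bound in \eqref{main:intro} we integrate out a family of smooth bumps on non-adjacent layers. This turns the constraint into springs attached at random points, and the bending energy transmits their effect to the rest of the layer. Integrating out variables to gain convexity is a device used for gradient models in \cite{CD}. Large regions without springs are controlled in terms of the unknown variance itself, and the resulting inequality closes. For the lower bound we use the Cram\'er--Rao inequality. We construct a deformation that moves a prescribed compression from narrow gaps to nearby wide ones, and show that its Fisher information is at most a constant times the harmonic energy.

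\section{The membrane stack and log-concave measures}\label{sec:model}

\subsection{The model}
Let $\T=(\Z/L\Z)^2$ and $\Lambda=(\Z/N\Z)\times\T$. We write $\nabla$ and $\Delta$ for the lattice gradient and Laplacian on $\T$. They act layer by layer on $u=(u_n(x))\in\R^\Lambda$. The vertical difference and the gaps are
$$
\partial u_n=u_n-u_{n-1}\,,\qquad g_n=D+\partial u_n\,.
$$
Note that $\sum_ng_n(x)=ND$ for each $x$. The symbols $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ refer to $\ell^2(\Lambda)$ or $\ell^2(\T)$.

\begin{definition}
The membrane stack with mean spacing $D>0$ is the probability measure
$$
\mu(du)=\frac1{Z(D)}\,e^{-\frac12\|\Delta u\|^2}\,\one\{g_n(x)>0\mbox{ for all }n,x\}\,du
$$
on $\R^\Lambda$ modulo constants.
\end{definition}

This measure is log-concave and invariant under translations of $\Lambda$. In particular $\E g_n(x)=D$ and $\E\Delta u=0$. We assume throughout the following condition on the shape of the sample.

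\begin{condition}\label{shape}
With $\xi=\max(D,1)$ and $\ell=L/\xi$, we have $\ell\ge16$ and $2\le N\le\ell^3$.
\end{condition}

The letters $c,C$ denote positive universal constants, and $a\asymp b$ means $cb\le a\le Cb$. For $(k,q)\ne0$ in the dual group of $\Lambda$, with coordinates in $(-\pi,\pi]$, the structure factor is
$$
S(k,q)=\frac1{NL^2}\,\E\Big|\sum_{n,x}u_n(x)e^{-i(k\cdot x+qn)}\Big|^2.
$$
We set $\omega(q)=2(1-\cos q)\asymp q^2$ and $\omega(k)=\omega(k_1)+\omega(k_2)\asymp|k|^2$. If $D\ge1$ and $j\ge0$, at most $C4^jL^2/D^2$ wave vectors have $|k|\le2^j/D$. Hence
\begin{equation}\label{sums}
\frac1{L^2}\sum_k\frac1{\omega(k)^2+D^{-4}}\le CD^2\,,\qquad
\frac1{L^2}\sum_k\frac{|k|}{\omega(k)^2+D^{-4}}\le CD\,.
\end{equation}

\subsection{Inequalities for log-concave measures}
By Pr\'ekopa's theorem, \cite{Prekopa}, marginals of log-concave functions are log-concave. The next lemma, \cite[Lemmas 5.4, 5.5 and 5.7]{LV}, therefore applies to every non-constant affine function of $u$.

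\begin{lemma}\label{onedim}
Let $X$ have a log-concave density and standard deviation $\sigma$. Then the density is at most $1/\sigma$,
$$
\mathbb P(X\ge\E X)\ge1/e\,,\qquad\mbox{and}\qquad\mathbb P(|X-\E X|\ge\lambda\sigma)\le e^{1-\lambda}\quad\mbox{for }\lambda>0\,.
$$
\end{lemma}

If in addition $X\ge0$, then
\begin{equation}\label{positive}
\sigma\le4\,\E X\,,\qquad\mathbb P(X\le s\,\E X)\le s\quad\mbox{for }0\le s\le1\,.
\end{equation}
The first bound follows from $\frac12\le\mathbb P(X\le2\E X)\le2\E X/\sigma$. The second holds because $s\mapsto\mathbb P(X>s\,\E X)$ is log-concave, and hence at least $e^{-s}$ on $[0,1]$.

We use the Brascamp--Lieb inequality, \cite[Theorem 4.1]{BL}, in the following form; see \cite{KM} for convex domains.

\begin{lemma}\label{BLlemma}
Let $\nu\propto e^{-W(y)}dy$ be a probability measure on an open convex set, where $W$ is $C^2$ with positive definite Hessian $W''$. If $f$ is linear and $f(v)^2\le R(y)\,W''(y)[v,v]$ for all $y$ and $v$, then $\Var_\nu f\le\E_\nu R$.
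\end{lemma}

Taking $W=\frac12\|\Delta u\|^2+\varepsilon\|\partial u\|^2$ and letting $\varepsilon\downarrow0$ gives
\begin{equation}\label{bending}
\Var\ip{b}{\Delta u}\le\|b\|^2\qquad\mbox{for all }b\in\R^\Lambda\,.
\end{equation}

\subsection{Tiles and bumps}\label{sec:bumps}
Fix a smooth function $\Psi:\R^2\to[0,1]$ that is supported in $[\frac14,\frac34]^2$ and equals one on $[\frac38,\frac58]^2$. For an integer $r\ge8$, the \emph{tiles} are the squares $r\alpha+[0,r)^2$ with $\alpha\in\{0,\dots,\lfloor L/r\rfloor-1\}^2$. The \emph{core} of a tile is $r\alpha+[\frac38r,\frac58r]^2$.

Let $\psi_\alpha$ be the positive multiple of $\Psi(x/r-\alpha)$ with $\|\Delta\psi_\alpha\|=1$. Smoothness and the Poincar\'e inequality on a tile give $\|\Delta\Psi(\cdot/r)\|\asymp1/r$. Therefore
\begin{equation}\label{bump}
0\le\psi_\alpha\le Cr\,,\qquad\psi_\alpha\ge c_0r\ \mbox{ on the core}\,,\qquad\psi_\alpha(0)=0\,,
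\end{equation}
with a universal $c_0>0$. The functions $\Delta\psi_\alpha$ have disjoint supports, so they are orthonormal.

\section{Entropic springs and upper bounds}\label{sec:upper}
In this section and the next we assume $D\ge1$.

\subsection{Convexity generated by a wall}
For $a<b$ define
$$
F(a,b)=-\log\int_a^be^{-t^2/2}\,dt\,.
$$

\begin{lemma}\label{wall}
The function $F$ is convex, increasing in $a$ and decreasing in $b$. If $a\ge-2$, then $F''(a,b)[v,v]\ge\frac12e^{-2}v_1^2$ for all $v=(v_1,v_2)$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the probability density on $[a,b]$ proportional to $e^{-t^2/2}$. Its mean is $m=\varphi(a)-\varphi(b)$. Differentiation gives $F_a=\varphi(a)$, $F_b=-\varphi(b)$ and
$$
F''[v,v]=\varphi(a)(m-a)\,v_1^2+\varphi(b)(b-m)\,v_2^2+\varphi(a)\varphi(b)\,(v_1-v_2)^2\,.
$$
All three terms are non-negative. Any density on $[a,\infty)$ satisfies $m-a\ge1/(2\max\varphi)$. If $a\ge-2$ then $\max\varphi\le e^2\varphi(a)$, and the claim follows.
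\end{proof}

\subsection{The compressibility bound}

\begin{theorem}[Upper bound]\label{upper}
For every $a\in\R^\Lambda$,
\begin{equation}\label{compress}
\Var\ip{a}{g}\le CD^4\|a\|^2\,.
\end{equation}
Consequently $S(k,q)\le C/\big(\omega(k)^2+D^{-4}\omega(q)\big)$ for all $(k,q)\ne0$.
\end{theorem}

\begin{proof}
The bounds \eqref{bending} and \eqref{compress} state that $\omega(k)^2S\le1$ and $\omega(q)S\le CD^4$. It therefore suffices to prove \eqref{compress}. Let $M\ge1$ be the smallest number such that $\Var\ip ag\le MD^4\|a\|^2$ for all $a$. It is finite because the gaps are bounded. We show that there is a universal $K_0\ge8$ such that
\begin{equation}\label{bootstrap}
M\le CK^8\big(1+M^4e^{-cK}\big)\qquad\mbox{for all }K\ge K_0\,.
\end{equation}
The choice $K=K_0+(4/c)\log M$ then gives $M\le C(1+\log M)^8$, and hence $M\le C$.

The cycle $\Z/N\Z$ is a union of at most three sets, none of which contains two adjacent layers. By the triangle inequality we may assume that $a$ is supported on the layers of one such set $\Nn$. We use tiles of side $r=\lceil KD\rceil$.

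\smallskip\noindent{\it Step 1: Coordinates.}
For $n\in\Nn$ put
$$
t_{n\alpha}=\ip{\Delta u_n}{\Delta\psi_\alpha}\,,\qquad y_n=u_n-\sum_\alpha t_{n\alpha}\psi_\alpha\,,
$$
and for $n\notin\Nn$ put $y_n=u_n$. This is a linear change of variables, with $y$ ranging over a subspace, and $\|\Delta u\|^2=\|\Delta y\|^2+\sum t_{n\alpha}^2$. The variables $t_{n\alpha}$ are centered, and by \eqref{bending} their covariance matrix is at most the identity. Up to an additive constant,
$$
\ip ag=f(y)+\sum_{n,\alpha}t_{n\alpha}\ip{a_n}{\psi_\alpha}\,,\qquad f(y)=\ip{a}{\partial y}\,.
$$
By \eqref{bump} the last sum has variance at most $Cr^4\|a\|^2$. It remains to estimate $\Var f$.

Each constraint $g_m(x)>0$ involves at most one of the $t_{n\alpha}$. The constraints that involve $t_{n\alpha}$ amount to $A_{n\alpha}(y)<t_{n\alpha}<B_{n\alpha}(y)$, where
\begin{equation}\label{barriers}
\begin{aligned}
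A_{n\alpha}&=\max_x\frac{-D-\partial y_n(x)}{\psi_\alpha(x)}=t_{n\alpha}-\min_x\frac{g_n(x)}{\psi_\alpha(x)}\,,\\
B_{n\alpha}&=\min_x\frac{D+\partial y_{n+1}(x)}{\psi_\alpha(x)}=t_{n\alpha}+\min_x\frac{g_{n+1}(x)}{\psi_\alpha(x)}\,,
\end{aligned}
\end{equation}
and $x$ ranges over $\{\psi_\alpha>0\}$. We call the tile $\alpha$ \emph{good} in layer $n$ if $A_{n\alpha}\ge-2$. This property depends only on $y$.

\smallskip\noindent{\it Step 2: Large squares contain good tiles.}
Fix $n\in\Nn$ and a square of side $jr\le L$, with $j\ge6$. The square contains at least $j^2/4$ tiles. Let $\bar t$ be the average of $t_{n\alpha}$ over these tiles, and let $\bar g$ be the average of $g_n$ over their cores. By \eqref{bump} and \eqref{barriers}, the average of $A_{n\alpha}$ is at least $\bar t-\bar g/(c_0r)$. If no tile is good, it follows that $\bar t<-1$ or $\bar g>c_0r$.

The variable $\bar t$ has standard deviation at most $2/j$. The variable $\bar g$ has mean $D$. Its standard deviation is at most $4D$ by \eqref{positive}, and at most $C\sqrt M D/j$ by the definition of $M$. Choose $K_0\ge2/c_0$, so that $c_0r-D\ge c_0KD/2$. By Lemma~\ref{onedim}, the probability that the square contains no good tile is at most
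\begin{equation}\label{nogood}
\beta_j=Ce^{-cj}+Ce^{-cK(1+j/\sqrt M)}\,.
\end{equation}

\smallskip\noindent{\it Step 3: The Hessian of the marginal.}
In the expressions of $A_{n\alpha}$ and $B_{n\alpha}$ as functions of $y$, replace $\max_xz_x$ by $\varepsilon\log\sum_xe^{z_x/\varepsilon}$ and $\min_xz_x$ by $-\varepsilon\log\sum_xe^{-z_x/\varepsilon}$. This gives smooth convex functions $A^\varepsilon_{n\alpha}\downarrow A_{n\alpha}$ and smooth concave functions $B^\varepsilon_{n\alpha}\uparrow B_{n\alpha}$ as $\varepsilon\downarrow0$. Define the probability measure
$$
\nu(du)\propto\exp\Big(-\frac1{2N^2D^2}\sum_mg_m(0)^2\Big)\prod_{n,\alpha}\one\{A^\varepsilon_{n\alpha}<t_{n\alpha}<B^\varepsilon_{n\alpha}\}\,\mu(du)\,.
$$
The exponential factor lies in $[e^{-1/2},1]$. Hence, for small $\varepsilon$, we have $\nu\le2\mu$ and $\Var_\mu f\le2\Var_\nu f$.

Under $\nu$, the variable $y$ has density proportional to $e^{-W}$ on an open convex set, where
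$$
W(y)=\frac12\|\Delta y\|^2+\frac1{2N^2D^2}\sum_m\big(D+\partial y_m(0)\big)^2+\sum_{n,\alpha}F\big(A^\varepsilon_{n\alpha}(y),B^\varepsilon_{n\alpha}(y)\big)\,.
$$
The derivative of $A^\varepsilon_{n\alpha}$ in a direction $v$ is a convex combination of the numbers $-\partial v_n(x)/\psi_\alpha(x)$. By \eqref{bump}, its absolute value is at least $cr^{-1}|\ip{\rho_{n\alpha}}{\partial v_n}|$, where $\rho_{n\alpha}$ is a probability vector on the tile that depends on $y$ but not on $v$. Lemma~\ref{wall} and the chain rule give
\begin{equation}\label{hessian}
W''[v,v]\ge\|\Delta v\|^2+\frac1{N^2D^2}\sum_m\partial v_m(0)^2+\frac c{r^2}\sum_{(n,\alpha)\ \mathrm{good}}\ip{\rho_{n\alpha}}{\partial v_n}^2\,.
\end{equation}
The last sum consists of the entropic springs. The first two terms, Lemma~\ref{threepoint}(b) and $N\le\ell^3$ give the crude bound
\begin{equation}\label{crude}
\|\partial v\|^2\le C(L^2N^2D^2+L^4)\,W''[v,v]\le CD^4\ell^8\,W''[v,v]\,.
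\end{equation}
In particular $W''$ is positive definite.

\smallskip\noindent{\it Step 4: Transmission to the springs.}
Let $J=\lfloor L/(11r)\rfloor$. If $J<6$ then $\ell\le CK$, and \eqref{bootstrap} follows from \eqref{crude} and Lemma~\ref{BLlemma}. Assume from now on that $J\ge6$.

For $n\in\Nn$ and $x\in\T$, let $j(n,x)$ be the least $j\in\{6,\dots,J\}$ such that each of the three squares of Lemma~\ref{threepoint}(a), with $s=jr$, contains a good tile in layer $n$. Put $j(n,x)=\infty$ if there is no such $j$. For finite $j$ we apply Lemma~\ref{threepoint}(a) to $w=\partial v_n$ at every site with $j(n,x)=j$, and sum. Each tile and each site is used at most $Cs^2$ times. Since $\|\nabla^2w\|=\|\Delta w\|$ on the torus, \eqref{hessian} gives
$$
\sum_{(n,x):\,j(n,x)=j}\partial v_n(x)^2\le Cj^4r^4\,W''[v,v]\,.
$$
Let $a^{(j)}$ be the restriction of $a$ to the sites with $j(n,x)=j$. By the Cauchy--Schwarz inequality and \eqref{crude}, the hypothesis of Lemma~\ref{BLlemma} holds with
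$$
R=Cr^4\sum_{j=6}^Jj^6\|a^{(j)}\|^2+CD^4\ell^8\|a^{(\infty)}\|^2\,.
$$
Since $\nu\le2\mu$, Step 2 gives $\nu(j(n,x)=j)\le6\beta_{j-1}$ for $6<j\le J$, and $\nu(j(n,x)=\infty)\le6\beta_J$. Using $\ell\le CKJ$ and \eqref{nogood}, we obtain
$$
\E_\nu R\le CK^8D^4\|a\|^2\Big(1+\sum_{j>6}j^6\beta_{j-1}+J^8\beta_J\Big)\le CK^8D^4\|a\|^2\big(1+M^4e^{-cK}\big)\,.
$$
This proves \eqref{bootstrap}.
\end{proof}

\subsection{Fluctuations of the gaps}
The lower bound uses two consequences of Theorem~\ref{upper}.

\begin{corollary}\label{gaps}
Let $(n,x)\in\Lambda$.

\noindent{\rm(a)} For every $I\subset\Z/N\Z$ we have $\Var\sum_{m\in I}g_m(x)\le C|I|D^2$.

\noindent{\rm(b)} For every integer $1\le r\le2D$ and every $\lambda>0$,
$$
\mu\Big(\max_{|z|_\infty\le r}|g_n(x+z)-g_n(x)|\ge\lambda\sqrt{Dr}\Big)\le Ce^{-c\lambda}\,.
$$
\end{corollary}

\begin{proof}
The covariance of $g$ has Fourier symbol $\omega(q)S(k,q)\le C/(\omega(k)^2+D^{-4})$, with the value zero at the origin. Thus
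$$
\Var\ip ag\le C\ip{a}{(\Delta^2+D^{-4})^{-1}a}\,.
$$
By \eqref{sums} this gives (a). Since $|1-e^{is}|^2\le2|s|$, it also gives $\Var(g_n(z)-g_n(z'))\le CD|z-z'|$.

For (b) we may assume $\lambda\ge1$. Join $x$ to each site of the square through successive dyadic grids. At level $l\ge0$ there are at most $C4^l$ possible links, each of length at most $C2^{-l}r$. On the event in (b), for some $l$ the increment of $g_n$ along one of these links is at least $c\lambda2^{-l/4}\sqrt{Dr}$ in absolute value. By Lemma~\ref{onedim} this has probability at most $\sum_lC4^l\exp(-c\lambda2^{l/4})\le Ce^{-c\lambda}$.
\end{proof}

\section{Fisher information and lower bounds}\label{sec:lower}

\subsection{An information inequality for tangent deformations}
For a function or vector field $G$ of $u$, we write $G'v$ for its derivative in the direction $v$.

\begin{definition}
A smooth bounded map $V:\R^\Lambda\to\R^\Lambda$ with bounded derivatives is a tangent field if it is unchanged when a constant is added to $u$, and if $\partial V_n(x)=0$ whenever $g_n(x)<D/24$. Its score and its Fisher information are
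$$
\score(V)=\ip{\Delta u}{\Delta V}-\tr V'\,,\qquad\Ii(V)=\E\,\score(V)^2\,.
$$
\end{definition}

The flow of a tangent field preserves the constraint, and $\Ii(V)$ is the Fisher information of the family obtained by transporting $\mu$ along this flow. The next lemma is the classical Cram\'er--Rao inequality for this family, together with the usual formula for the variance of a divergence.

\begin{lemma}\label{CR}
If $V$ is a tangent field and $\phi\in\R^\Lambda$ has sum zero, then
$$
\ip{\phi}{\E V}^2\le\Var\ip\phi u\;\Ii(V)\,,\qquad\Ii(V)=\E\|\Delta V\|^2+\E\,\tr(V'V')\,.
$$
\end{lemma}

\begin{proof}
The normal component of $V$ vanishes on each face of $\{g>0\}$. Since $V'$ annihilates constants, traces are the same on $\R^\Lambda$ and on the quotient. Integration by parts therefore gives
\begin{equation}\label{ibp}
\E[G'V]=\E[G\,\score(V)]
\end{equation}
for smooth $G$ on the quotient such that $G$ and $G'$ grow at most polynomially. The choices $G=1$ and $G=\ip\phi u$, with the Cauchy--Schwarz inequality, prove the first claim.

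Differentiating the score gives
$$
\score(V)'V=\|\Delta V\|^2+\tr(V'V')+\score(V'V)\,.
$$
The field $V'V$ is also tangent, so its score has mean zero. The second claim now follows from \eqref{ibp} with $G=\score(V)$.
\end{proof}

\subsection{Moving the compression to wide gaps}
A deterministic displacement $\phi$ changes the $n$-th gap by $\partial\phi_n$, and so it is not tangent. We apply this change instead to the first of the gaps $n,n+1,\dots$ that is wide near $x$. The neighborhood in which the width is tested shrinks as the search proceeds.

Let $\delta\in(0,1]$ be a universal constant, to be fixed in Lemma~\ref{tails}. For $i\ge0$ put $r_i=\lfloor\delta D/(i+1)\rfloor$ and $Q_i=\{z:|z|_\infty\le r_i\}$. Choose a smooth function $\Theta_i:\R^{Q_i}\to[0,1]$ with bounded derivatives such that
\begin{equation}\label{Theta}
\Theta_i(w)=0\ \mbox{ if }\min w\le\frac D{24}\,,\qquad
\Theta_i(w)=1\ \mbox{ if }\min w\ge\frac D{12}\,,\qquad
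\sum_z\Big|\frac{\partial\Theta_i}{\partial w_z}\Big|\le\frac CD\,.
\end{equation}
It is obtained by mollifying a Lipschitz function of $\min w$. Choose also a probability vector $\zeta_i$ on $Q_i$ with $\|\nabla^l\zeta_i\|_{\ell^1}\le C(1+r_i)^{-l}$ for $l\le2$. Define
$$
\chi_{n,i}(x)=\sum_z\zeta_i(x-z)\,\Theta_i\big(g_n(z+\cdot)\big)\,,\qquad
P_{n,i}=\prod_{j=0}^i(1-\chi_{n+j,j})\,,\qquad P_{n,-1}=1\,.
$$
By construction,
\begin{equation}\label{chi}
\chi_{n,i}(x)=0\ \mbox{ if }g_n(x)\le\frac D{24}\,,\qquad
\chi_{n,i}(x)=1\ \mbox{ if }\min_{|z|_\infty\le2r_i}g_n(x+z)\ge\frac D{12}\,.
\end{equation}
For $i\ge D$ we have $r_i=0$, and among any $N$ consecutive gaps at $x$ one is at least $D$. Hence $P_{n,i}=0$ for $i\ge D+N$.

For $\phi\in\R^\Lambda$ put $a=\partial\phi$ and define
\begin{equation}\label{field}
V_n=\phi_n-\sum_{i\ge0}a_{n-i}P_{n-i,i}\,.
\end{equation}
The sum is finite, and
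$$
\partial V_n=\sum_{i\ge0}a_{n-i}\big(P_{n-i,i-1}-P_{n-i,i}\big)=\sum_{i\ge0}a_{n-i}P_{n-i,i-1}\,\chi_{n,i}\,.
$$
By \eqref{chi}, $V$ is a tangent field.

\begin{lemma}\label{tails}
The constant $\delta$ can be chosen so that
\begin{equation}\label{wide}
\mu\Big(\min_{|z|_\infty\le2r_0}g_n(x+z)\ge\frac D{12}\Big)\ge\frac34\,.
\end{equation}
With this choice, $\theta_i:=\mu(P_{n,i}(x)\ne0)$ satisfies $\theta_0\le\frac14$ and $\theta_i\le Ce^{-c\sqrt i}$.
\end{lemma}

\begin{proof}
Let $O_{n,j}$ be the event that $|g_n(x+z)-g_n(x)|\ge D/24$ for some $|z|_\infty\le2r_j$. By Corollary~\ref{gaps}(b),
$$
\mu(O_{n,j})\le C\exp\big(-c\sqrt{(j+1)/\delta}\big)\,.
$$
Outside $O_{n,j}\cup\{g_n(x)<D/8\}$ we have $g_n(x+z)\ge D/12$ for all $|z|_\infty\le2r_j$. By \eqref{positive}, $\mu(g_n(x)<D/8)\le\frac18$. Fix $\delta$ so that $\mu(O_{n,0})\le\frac18$. This proves \eqref{wide} and the bound on $\theta_0$.

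Let $i\ge1$ and suppose that $P_{n,i}(x)\ne0$. Consider the $m=\lceil i/2\rceil$ indices $j\in(i/2,i]$. Either $O_{n+j,j}$ occurs for one of them, or $g_{n+j}(x)<D/8$ for all of them. The first alternative has probability at most $Cie^{-c\sqrt i}$. The second is impossible if $m\ge N$. If $m<N$, the sum of these gaps has mean $mD$ and, by Corollary~\ref{gaps}(a), variance at most $CmD^2$. By Lemma~\ref{onedim} the second alternative then has probability at most $Ce^{-c\sqrt m}$.
\end{proof}

\subsection{The lower bound}
Define the harmonic energy and an auxiliary Euclidean norm by
$$
\Ee(\phi)=\|\Delta\phi\|^2+D^{-4}\|\partial\phi\|^2\,,\qquad\|v\|_*^2=\|\Delta v\|^2+D^{-4}\|v\|^2\,.
$$

\begin{lemma}\label{fisher}
The field \eqref{field} satisfies $\Ii(V)\le C\,\Ee(\phi)$.
\end{lemma}

\begin{proof}
Let $\eta$ be a centered Gaussian vector in $\R^\Lambda$ with covariance $(\Delta^2+D^{-4})^{-1}$, independent of $u$. It is a standard Gaussian vector for the norm $\|\cdot\|_*$. In any Euclidean structure, the trace of the square of an operator is at most its squared Hilbert--Schmidt norm. Hence $\tr(V'V')\le\E_\eta\|V'\eta\|_*^2$, and Lemma~\ref{CR} gives
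\begin{equation}\label{HS}
\Ii(V)\le2\|\Delta\phi\|^2+2\,\E\|V-\phi\|_*^2+\E\|V'\eta\|_*^2\,.
\end{equation}
Both $\phi-V$ and $-V'\eta$ have $n$-th layer $\sum_ia_{n-i}X_{n-i,i}$. In the first case $X_{n,i}=P_{n,i}$, and in the second $X_{n,i}=P_{n,i}'\eta$. We claim that in both cases
\begin{equation}\label{Xbound}
\E|\nabla^lX_{n,i}(x)|^2\le C(i+1)^{10}\,\theta_i\,D^{-2l}\,,\qquad l=0,1,2\,.
\end{equation}

Fix $u$. The bounds on $\zeta_j$ give $|\nabla^l\chi_{m,j}|\le C((j+1)/D)^l$. By \eqref{sums} we have $\E\,\eta_m(x)^2\le CD^2$. Together with \eqref{Theta}, this shows that the derivative of $\Theta_j(g_m(z+\cdot))$ in the direction $\eta$ has $L^2(\eta)$ norm at most $C$. Therefore $\nabla^l(\chi_{m,j}'\eta)(x)$ also has $L^2(\eta)$ norm at most $C((j+1)/D)^l$.

By the product rule, $\nabla^lX_{n,i}(x)$ is a sum of at most $(i+1)^{l+1}$ terms, each of $L^2(\eta)$ norm at most $C((i+1)/D)^l$. Moreover $P_{n,i}(z)$ is a smooth non-negative function of $u$, so its derivative vanishes wherever it does. Hence $\nabla^lX_{n,i}(x)=0$ unless $P_{n,i}(z)\ne0$ for some $z$ within distance two of $x$. Integrating over $u$ proves \eqref{Xbound}.

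Summation by parts gives $D^{-2}\|\nabla a\|^2\le D^{-2}\|a\|\,\|\Delta a\|\le\|a\|_*^2$. Since $a$ is deterministic, \eqref{Xbound} and the product rule now yield
$$
\E\sum_n\|a_nX_{n,i}\|_*^2\le C(i+1)^{10}\,\theta_i\,\|a\|_*^2\,.
$$
The series $\sum_i(i+1)^5\sqrt{\theta_i}$ is bounded by Lemma~\ref{tails}. By Minkowski's inequality, the last two terms of \eqref{HS} are at most $C\|a\|_*^2$. Finally $\|a\|_*^2\le4\,\Ee(\phi)$.
\end{proof}

\begin{theorem}[Lower bound]\label{lower}
For all $(k,q)\ne0$,
$$
S(k,q)\ge\frac{c}{\omega(k)^2+D^{-4}\omega(q)}\,.
$$
\end{theorem}

\begin{proof}
By translation invariance, $b_i=\E[P_{n,i-1}(x)-P_{n,i}(x)]$ does not depend on $(n,x)$. These numbers are non-negative and sum to one, and $b_0\ge\frac34$ by Lemma~\ref{tails}. Summation by parts in \eqref{field} gives $\E V_n=\sum_ib_i\phi_{n-i}$. Hence
$$
\ip{\phi}{\E V}\ge(2b_0-1)\|\phi\|^2\ge\tfrac12\|\phi\|^2\,.
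$$
For $\phi\neq0$ with sum zero, Lemmas~\ref{CR} and \ref{fisher} give $\Var\ip\phi u\ge c\|\phi\|^4/\Ee(\phi)$. Take $\phi_n(x)=\cos(k\cdot x+qn)$. Then $\Var\ip\phi u=S(k,q)\|\phi\|^2$ and $\Ee(\phi)=(\omega(k)^2+D^{-4}\omega(q))\|\phi\|^2$.
\end{proof}

\begin{remark}{\rm
If $q=0$ then $V=\phi$, and Lemma~\ref{CR} and \eqref{bending} together give the identity $S(k,0)=\omega(k)^{-2}$. The constraint thus leaves the bending rigidity unchanged.}
\end{remark}

\section{The Landau--Peierls instability and the steric pressure}\label{sec:applications}

\subsection{Layer displacements and Bragg peaks}
We take $N=\lfloor\ell\rfloor^2$, the aspect ratio at which the softest bending and compression modes have comparable energy. Sites are represented with $|n|\le N/2$ and $|x|_\infty\le L/2$.

\begin{theorem}[Landau--Peierls instability]\label{LP}
Let $D\ge1$ and $N=\lfloor\ell\rfloor^2$.

\noindent{\rm(a)} If $R:=|n|+|x|^2/D^2\ge1$, then
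$$
\Var\big(h_n(x)-h_0(0)\big)\asymp D^2\log(1+R)\,.
$$

\noindent{\rm(b)} For every real $\lambda\ne0$,
$$
\E\Big|\frac1{NL^2}\sum_{n=1}^N\sum_{x\in\T}e^{i\lambda h_n(x)/D}\Big|^2\le\frac C{|\lambda|\sqrt{\log\ell}}+\frac C\ell\,.
$$
\end{theorem}

\begin{proof}
(a) By Theorems~\ref{upper} and \ref{lower}, the variance is comparable to $D^2\Sigma$, where
$$
\Sigma=\frac1{N\ell^2}\sum_{(k,q)\ne0}\frac{1-\cos(k\cdot x+qn)}{|Dk|^4+q^2}\,.
$$
For $\tau\in\{1,\frac12,\frac14,\dots\}$ let $\Gamma_\tau$ be the set of wave vectors with $D|k|_\infty\le\pi\sqrt\tau$ and $|q|\le\pi\tau$. Then $|\Gamma_\tau|\asymp N\ell^2\tau^2$ if $\tau\ge\ell^{-2}$, and $\Gamma_\tau=\{0\}$ otherwise. Let $m_\tau$ be the average of $1-\cos(k\cdot x+qn)$ over $\Gamma_\tau$. On $\Gamma_1\setminus\{0\}$ we have $(|Dk|^4+q^2)^{-1}\asymp\sum_\tau\tau^{-2}\one_{\Gamma_\tau}$. The remaining wave vectors contribute at most $C$ to $\Sigma$, by \eqref{sums}. Thus
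$$
c\sum_\tau m_\tau\le\Sigma\le C+C\sum_\tau m_\tau\,.
$$
The bound $m_\tau\le C\min(1,\tau R)$ gives $\Sigma\le C\log(1+R)$.

For the converse, $1-m_\tau$ is a product of three normalized Dirichlet kernels. The average of $e^{ik_1x_1}$ over $m$ consecutive frequencies has modulus at most $L/(2m|x_1|)$, and similarly for the other two coordinates. Hence $m_\tau\ge\frac12$ when $\tau R\ge C$; for large $C$ such $\tau$ exceed $\ell^{-2}$, since $R\le\ell^2$. We also have $m_1\ge\frac15$. Indeed $m_1=1$ if $n\ne0$, while if $n=0$ then $|x|_\infty\ge D/\sqrt2$ and $|1-m_1|\le\ell/(\sqrt2(\ell-1))<\frac45$. These two bounds give $\Sigma\ge c\log(1+R)$.

(b) A log-concave density is unimodal. If its standard deviation is $\sigma$, its total variation is at most $2/\sigma$ by Lemma~\ref{onedim}, so its Fourier transform at $s$ is at most $2/(|s|\sigma)$ in modulus. Expand the square in (b). By (a), each pair of sites at separation $R\ge\ell$ contributes at most $C/(|\lambda|\sqrt{\log\ell})$. The other pairs form a fraction at most $C/\ell$ of all pairs.
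\end{proof}

For $\lambda\in2\pi\Z\setminus\{0\}$, the quantity in (b) is the normalized intensity of a Bragg reflection. It equals one for a perfectly periodic stack, and here it tends to zero as $\ell\to\infty$, uniformly in $D$.

\subsection{Helfrich's law}
The pressure is $p(D)=(NL^2)^{-1}\frac{d}{dD}\log Z(D)$.

\begin{theorem}[Steric pressure]\label{helfrich}
For all $D>0$ we have $p(D)\asymp\min(D^{-1},D^{-3})$.
\end{theorem}

\begin{proof}
For $b\in\R^\Lambda$ let $Z(b)$ be the integral of $e^{-\|\Delta u\|^2/2}$ over the polyhedron $\{\partial u>-b\}$. Near $b\equiv D$ its faces lie in distinct hyperplanes, so $Z$ is $C^1$ there. By translation invariance, every partial derivative of $\log Z$ at $b\equiv D$ equals $p(D)$. For a function $\psi\ge0$ on $\T$ put $G(s)=\mu(g_0>s\psi\mbox{ on }\T)$, $s\ge0$. Then
\begin{equation}\label{contact}
-G'(0)=p(D)\sum_x\psi(x)\,.
\end{equation}

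By Pr\'ekopa's theorem $G$ is log-concave. Since $G(0)=1$, we have $-G'(0)\le s^{-1}\log(1/G(s))$ for $s>0$. Taking $\psi=\one_{\{0\}}$ and $s=D$, Lemma~\ref{onedim} gives $p(D)\le1/D$. If $D\ge1$, let $\psi$ be the indicator of $\{|z|_\infty\le2r_0\}$, which has at least $cD^2$ sites, and let $s=D/12$. Then \eqref{wide} gives $p(D)\le CD^{-3}$.

For the lower bound let $\psi$ be a single bump of Section~\ref{sec:bumps}, with $r=\lceil8\xi\rceil$. Write $t=\ip{\Delta u_0}{\Delta\psi}$, and let $y$ be $u$ with $t\psi$ subtracted from layer $0$. Given $y$, the variable $t$ is a standard Gaussian restricted to an interval $(A,B)$, with $A$ and $B$ as in \eqref{barriers}. Moreover $G(s)=\mu(t>A+s)$.

Fix a site $x$ in the core. By \eqref{bending} and Markov's inequality, with probability at least $\frac12$ we have both $|t|\le2$ and $g_0(x)+g_1(x)\le8D$. On this event $B-A\le CD/r\le C$ and $|A|,|B|\le C$. The conditional density of $t$ at $A$ is then at least $cr/D$. Fatou's lemma gives $-G'(0)\ge cr/D$. Since $\sum_x\psi(x)\le Cr^3$, we conclude from \eqref{contact} that $p(D)\ge c/(D\xi^2)$.
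\end{proof}

\begin{remark}{\rm
For membranes with bending rigidity $\kappa$, temperature $T$, mean spacing $d$ and lattice spacing $a$, one has $D=(d/a)\sqrt{\kappa/k_BT}$. For $D\ge1$ the physical pressure is therefore of order $(k_BT)^2/(\kappa d^3)$, and the coefficient of the logarithm in Theorem~\ref{LP} is of order $d^2$. Both statements are uniform as $a\to0$.}
\end{remark}

\section{Conclusions}\label{conclusions}
We showed that the non-crossing constraint alone gives a stack of membranes a compression modulus of order $D^{-4}$, in the sense of two-sided bounds on the covariance at every wave vector. This establishes the Landau--Peierls logarithm and the absence of Bragg peaks for Helfrich's model, and the same estimates give the order of its pressure at all spacings.

The results determine orders of magnitude only. They do not identify the coefficient in Helfrich's law or prove Caill\'e's algebraic decay of correlations. They also concern the small-gradient bending energy in \eqref{model:intro}. The logarithmic corrections predicted for fully rotation-invariant smectics, \cite{GP}, and the Landau--Peierls statement for general particle systems are not addressed.

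\appendix
\section{Lattice interpolation inequalities}\label{appendix}
For $Q\subset\T$ write $\|\nabla^2w\|_Q^2=\sum_{z\in Q}\sum_{i,j}(\nabla_i\nabla_jw(z))^2$. By Parseval's identity, $\|\nabla^2w\|_\T=\|\Delta w\|$.

\begin{lemma}\label{threepoint}
Let $w:\T\to\R$.

\noindent{\rm(a)} Let $s\ge1$ be an integer with $11s\le L$, and let $Q=x+[0,11s)^2$. Let $\rho_0,\rho_1,\rho_2$ be probability vectors supported, respectively, on the squares
$$
x+[0,s)^2\,,\qquad x+10se_1+[0,s)^2\,,\qquad x+10se_2+[0,s)^2\,.
$$
Then
$$
w(x)^2\le C\sum_{i=0}^2\ip{\rho_i}{w}^2+Cs^2\|\nabla^2w\|_Q^2\,.
$$

\noindent{\rm(b)} $\|w\|^2\le CL^2w(0)^2+CL^4\|\Delta w\|^2$.
\end{lemma}

\begin{proof}
(a) Identify $Q$ with a square in $\Z^2$. For each subsquare $Q'$ of side $s'\ge2$, two applications of the Poincar\'e inequality give an affine function $w_{Q'}$ with
$$
\|w-w_{Q'}\|_{\ell^2(Q')}\le Cs'^2\|\nabla^2w\|_Q\,.
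$$
Given $z\in Q$, take nested squares that contain $z$, with sides halving (rounded up) from $11s$ to $2$. The maximum of an affine function on a square of side $s'$ is at most $C/s'$ times its $\ell^2$ norm there. Hence consecutive affine approximations differ at $z$ by at most $Cs'\|\nabla^2w\|_Q$. Summing over the squares gives
$$
\max_Q|w-w_Q|\le Cs\|\nabla^2w\|_Q\,.
$$
The barycenters of $\rho_0,\rho_1,\rho_2$ span a triangle of area at least $cs^2$ in the convex hull of $Q$. Therefore $|w_Q(x)|\le C\max_i|\ip{\rho_i}{w_Q}|$, and (a) follows.

(b) Let $\bar w$ be the mean of $w$. Fourier inversion gives
$$
\max|w-\bar w|^2\le\frac1{L^2}\sum_{k\ne0}\omega(k)^{-2}\,\|\Delta w\|^2\le CL^2\|\Delta w\|^2\,.
$$
Thus $w(z)^2\le2w(0)^2+CL^2\|\Delta w\|^2$ for every $z$, and we sum over $z$.
\end{proof}

\end{document}
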